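\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Ad}{\mathbf{A}}
\newcommand{\Bx}{\mathbf{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rd}{\mathrm{rd}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rk}{rk}

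\title{Rational points on complete intersections,\\ uniformly in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Manin--Peyre conjecture holds uniformly over all number fields for smooth complete intersections in Birch's range. This range includes every smooth hypersurface of degree $d$ in $n>2^d(d-1)$ variables. The number of $K$-points of absolute height at most $B$ equals Peyre's prediction up to a factor $1+O(B^{-\eta})$, as soon as $B$ exceeds a fixed power of the root discriminant of $K$ and of the height of the equations. All constants depend only on the number of variables, and in particular not on $[K:\Q]$. Congruence conditions are allowed. We deduce a search bound that is polynomial in the root discriminant, and a count of the points of bounded height along class field towers. The proof is an adelic circle method in which no basis of $K$ is chosen.
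\end{abstract}

\noindent{\small 2020 \emph{Mathematics Subject Classification.} 11P55, 11D45, 11G35, 11G50, 14G05.}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $K$ be a number field of degree $m$. Let $D$ be the absolute value of its discriminant, and $\rd_K=D^{1/m}$ its root discriminant. Consider forms $\ff=(f_1,\dots,f_R)$ of degree $d\ge2$ in $K[x_1,\dots,x_n]$, and the variety $X\subset\PP^{n-1}$ that they define. Write $n^*$ for the dimension of the affine variety on which the Jacobian matrix of $\ff$ has rank less than $R$. Birch's condition is
\begin{equation}\label{birch}
n-n^*>R(R+1)(d-1)2^{d-1}.
\end{equation}
For a smooth hypersurface it reads $n>2^d(d-1)$. Under this condition, the integral zeros of $\ff$ in expanding boxes were counted by Birch \cite{Bir62} for $K=\Q$ and by Skinner \cite{Ski97} for any $K$. Frei and Madritsch \cite{FM17} corrected and extended the latter work. These counts yield a case of the conjecture of Manin \cite{FMT89} and Peyre \cite{Pey95}.

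\begin{theorem*}[\cite{Ski97,Lou15,FM17}]
Fix $K$ and a smooth complete intersection $X$ over $K$ satisfying \eqref{birch}. As $B\to\infty$, the number of points of $X(K)$ of absolute height at most $B$ is
\[
(c_{X,K}+o(1))\,B^{m(n-Rd)},
\]
where $c_{X,K}$ is Peyre's constant.
\end{theorem*}

Here the number of variables is independent of $K$, but the error term is not. So the theorem leaves a question open: \emph{how large must $B$ be, in terms of $K$, for the formula to hold?} One cannot sum or compare these counts over varying fields without an answer. The question is most pressing in the infinite towers of bounded root discriminant constructed by Golod and Shafarevich \cite{GS64}. There the main term grows exponentially with $m$ for a large \emph{fixed} $B$, and a statement about $B\to\infty$ gives no information.

The answer can be guessed from function fields, where $m\log B$ corresponds to the degree of a curve and $\frac12\log D$ to its genus. Hase-Liu \cite{HL24} developed a circle method for curves of any genus, which applies once the degree is large in terms of the genus. A range linear in the genus would correspond to $B\ge(2\,\rd_K)^A$, with $A$ independent of $K$.

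Several uniform results are known over number fields. For projective space, Widmer \cite{Wid10} made the dependence on $K$ in Schanuel's theorem explicit, with constants depending on $m$, and Loher and Masser \cite{LM04} gave upper bounds that are explicit in $m$. For one quadratic form, Vaaler \cite{Vaa87} bounded the smallest zero in terms of the height of the form and the discriminant of the field. Over $\Q$, van Ittersum \cite{vI20} proved Birch's theorem with polynomial dependence on the coefficients. To our knowledge, no asymptotic formula in Birch's range was known with control of the dependence on $m$.

We prove the formula in the range suggested by function fields. This range is best possible up to the value of $A$. We do not optimise $A$, and we do not improve on condition \eqref{birch}.

\subsection{Our framework}

We assume \eqref{birch} throughout, and put
\[
a:=n-Rd,\qquad e:=n-1-R .
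\]
Both numbers are at least $3$. The letters $A$, $C$ and $\eta$ denote positive constants that \emph{depend only on $n$}. They may change from one occurrence to the next, and we always take $\eta\le1$. Implied constants also depend only on $n$, unless stated otherwise. Note that $d$ and $R$ are bounded in terms of $n$.

\paragraph{Places and heights.}
The absolute values $|\cdot|_v$ are normalised so that the product formula holds. At a complex place, $|\cdot|_v$ is therefore the square of the modulus. At a finite place, $\OO_v$ is the valuation ring, $q_v$ the size of the residue field and $\fd_v$ the different. For $x\in K_v^r$ we put $\|x\|_v=\max_i|x_i|_v$ if $v$ is finite. If $v$ is infinite, $\|x\|_v$ is the Euclidean norm raised to the power $[K_v:\mathbb R]$. The absolute heights of a point $x\in\PP^{n-1}(K)$ and of $\ff$ are
\[
H(x):=\prod_v\|x\|_v^{1/m},\qquad H(\ff):=\prod_v\max(1,|\ff|_v)^{1/m},
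\]
where $|\ff|_v$ is the largest absolute value of a coefficient of $\ff$.

\paragraph{Measures.}
Let $\Ad$ be the ring of adeles of $K$, and $|t|=\prod_v|t_v|_v$ the norm of an idele $t$. The measure $\mathrm dx_v$ gives mass $1$ to $\OO_v$ at a finite place. It is Lebesgue measure at a real place, and twice Lebesgue measure at a complex place. On $\Ad$ we use $\mathrm dx=D^{-1/2}\prod_v\mathrm dx_v$, so that $\Ad/K$ has volume $1$.

\paragraph{The naive count.}
A \emph{weight} is a function $\Phi=\prod_v\Phi_v$ on $\Ad^n$ with the following properties, for some non-zero ideal $\fm\subset\OO_K$ and some numbers $S_v\ge1$.
\begin{itemize}
\item Each $\Phi_v$ is supported in $\{x:\max_i|x_i|_v\le1\}$.
\item At a finite place, $|\Phi_v|\le1$ and $\Phi_v$ is invariant under translation by $\fm\OO_v^n$. If $v\nmid\fm$, it is the indicator function of $\OO_v^n$.
\item At an infinite place, $\Phi_v$ is smooth and its derivatives of orders $0$ to $2n+6$ are bounded by $S_v$.
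\end{itemize}
We then say that $\Phi$ has \emph{complexity} at most $S:=\Nm\fm\prod_{v\mid\infty}S_v$. For an idele $t$ and $\nu\in K^R$, the naive count is
\[
M(\Phi,t,\nu):=\sum_{x\in K^n,\ \ff(x)=\nu}\Phi(x/t).
\]
The finite part of $t$ selects a fractional ideal, and its infinite part selects a box of any shape. We write $\sigma_v$ for the density on $K_v^R$ of the push-forward of $\Phi_v\,\mathrm dx_v$ by $\ff$.

\paragraph{Rational points.}
We call $X$ \emph{smooth} if the Jacobian matrix has rank $R$ at every geometric point of $Y:=\{\ff=0\}\smallsetminus\{0\}$. In that case $\dim X=e$. Let $\lambda_v$ be the Leray measure on $Y(K_v)$, defined by the differential form $\omega$ with $\omega\wedge\mathrm df_1\wedge\dots\wedge\mathrm df_R=\mathrm dx_1\wedge\dots\wedge\mathrm dx_n$. This form is homogeneous of degree $a$, so there is a measure $\tau_v$ on $X(K_v)$ such that
\begin{equation}\label{leray}
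\int_{Y(K_v)}g(y)\|y\|_v^{-a}\dd\lambda_v(y)=\int_{X(K_v)}\int_{K_v^\times}g(uy)\frac{\mathrm du_v}{|u|_v}\dd\tau_v([y]).
\end{equation}
It is Peyre's local measure for the metric induced by $\|\cdot\|_v$ on the anticanonical bundle $\OO_X(a)$. Let $\rho_K$ be the residue of $\zeta_K$ at $1$. The Tamagawa measure on $X(\Ad)$ is
\[
\tau:=\rho_KD^{-e/2}\prod_{v\mid\infty}\tau_v\prod_{v\nmid\infty}(1-q_v^{-1})\tau_v ,
\]
and Peyre's constant is $\tau(X(\Ad))/a$.

Fix a non-zero ideal $\fm\subset\OO_K$ and, for each $v\mid\fm$, a subset $W_v\subset\PP^{n-1}(\OO_v/\fm\OO_v)$. For $v\mid\fm$, let $\Omega_v$ be the set of points of $X(K_v)$ that reduce into $W_v$. At the other places let $\Omega_v=X(K_v)$. We put $\Omega:=\prod_v\Omega_v$ and
\[
N_K(B\mid\Omega):=\#\{x\in X(K)\cap\Omega: H(x)\le B\}.
\]
When $\fm=\OO_K$ there are no conditions, and we write $N_K(B)$.

\subsection{Results}

\begin{theoremintro}[The naive count]\label{thm_naive}
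Let $K$ be any number field, let $\ff$ satisfy \eqref{birch}, and let $\Phi$ be a weight of complexity at most $S$. Put $\Delta:=2^mD\,H(\ff)^mS$. Let $\nu\in K^R$, and let $t$ be an idele of norm $T\ge1$. Then the densities $\sigma_v$ exist and are continuous, the product
\[
\fS:=D^{-(n-R)/2}\prod_v\sigma_v(t_v^{-d}\nu)
\]
converges absolutely, $|\fS|\le\Delta^A$, and
\[
\big|M(\Phi,t,\nu)-\fS\,T^a\big|\le\Delta^AT^{a-\eta}.
\]
\end{theoremintro}

The saving is a fixed power of the \emph{norm} $T$. For a box of side $B$ it is therefore $B^{-\eta m}$, which is exponentially small in the degree. This theorem is the main step towards the following one.

\begin{theoremintro}[Manin--Peyre conjecture, uniformly in the field]\label{thm_main}
There exist $A,\eta>0$, depending only on $n$, with the following property. Let $K$ be any number field, and let $X$ be smooth over $K$ and satisfy \eqref{birch}. Suppose that $\Omega\neq\varnothing$, and put
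\[
\delta:=2\,\rd_K\,H(\ff)\,(\Nm\fm)^{1/m}.
\]
Then for all $B\ge\delta^A$,
\[
N_K(B\mid\Omega)=\frac{\tau(\Omega)}{a}\,B^{ma}\,\big(1+O(B^{-\eta})\big),
\]
where the implied constant depends only on $n$. Moreover $\delta^{-Am}\le\tau(\Omega)\le\delta^{Am}$.
\end{theoremintro}

The first consequence is a uniform and effective form of the Hasse principle, with approximation at finite places.

\begin{corollaryintro}\label{cor_search}
Under the hypotheses of theorem \ref{thm_main}, there is a point $x\in X(K)\cap\Omega$ with $H(x)\le\delta^A$.
\end{corollaryintro}

The second concerns one variety over varying fields.

\begin{corollaryintro}\label{cor_tower}
Let $X$ be smooth over a number field $K_0$, satisfy \eqref{birch}, and have points over every completion of $K_0$. There is a constant $C_X$ such that, for every finite extension $K/K_0$ and every $B\ge C_X\rd_K^A$,
\[
\log N_K(B)=am\log B-\frac e2\log D+\log\rho_K+O_X(m).
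\]
At least half of the points counted by $N_K(B)$ generate $K$ over $K_0$.
\end{corollaryintro}

In particular, along a tower of bounded root discriminant, a single value of $B$ works in every layer. Each layer is generated by a point of $X$ of height at most $B$, and the number of such points is exponential in the degree.

A power of $\rd_K$ is needed in these statements. Take $X$ as in corollary \ref{cor_tower}. Proposition \ref{prop_euler} and \eqref{residue} below give $\tau(X(\Ad))\le C_X^mD^{(1-e)/2}$. Since $N_K(B)$ is an integer, Peyre's formula cannot hold with relative error at most $1/2$ unless $B\gg_X\rd_K^{(e-1)/(2a)}$.

\subsection{Structure of the paper}

The usual approach chooses an integral basis and works in $\mathbb R^{mn}$. Constants that are harmless for a fixed field, such as those in Minkowski's second theorem, then have size $m^{cm}$, whereas we can only afford $C^m$.

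Section \ref{sec_prelim} `Preliminaries' contains counting lemmas for adelic boxes that lose only $C^m$, and a Tauberian lemma with the same property. Section \ref{sec_circle} `Circle method' proves theorem \ref{thm_naive}. Its central point is lemma \ref{lem_shrink}, a form of Davenport's shrinking lemma that does not use successive minima. Section \ref{sec_points} `The set of rational points' passes to the height zeta function, bounds Peyre's constant, and deduces theorem \ref{thm_main} and the corollaries.

\section{Preliminaries}\label{sec_prelim}

We write $U\lesssim V$ for $|U|\le\Delta^AV$, with $\Delta$ as in theorem \ref{thm_naive}. Thus $C^m\lesssim1$ and $D\lesssim1$. We often use the inequality $\zeta_K(s)\le\zeta(s)^m$, valid for real $s>1$. In this section, $r$ is an integer with $1\le r\le2n$.

\subsection{Adelic boxes}

Let $\Bx:=\{x\in\Ad:|x_v|_v\le1\text{ for all }v\}$. For a real number $\lambda>0$, let $[\lambda]$ be the idele equal to $\lambda$ at the infinite places and to $1$ at the finite ones. It has norm $\lambda^m$. We have $[\lambda]\Bx+[\mu]\Bx\subset[\lambda+\mu]\Bx$. A \emph{box} in $\Ad^r$ is a set $\Pi=t_1\Bx\times\dots\times t_r\Bx$, where the $t_i$ are ideles.

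\begin{lemma}\label{lem_box}
\begin{enumerate}
\item Let $\Lambda\subset\Ad^r$ be a subgroup, $\Pi$ a box, $y\in\Ad^r$ and $\lambda\ge1$. Then
\[
\#\big(\Lambda\cap(y+[\lambda]\Pi)\big)\le(C\lambda)^{mr}\,\#(\Lambda\cap\Pi).
\]
\item If $|t|<1$ then $K\cap t\Bx=\{0\}$. For any idele $t$ and any $y\in\Ad$, we have
\[
\#(K\cap(y+t\Bx))\le C^m\max(1,|t|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Working at one infinite place at a time, cover $y+[\lambda]\Pi$ by at most $(C\lambda)^{mr}$ translates of $[1/2]\Pi$. Two points of $\Lambda$ in the same translate differ by an element of $\Lambda\cap\Pi$. This proves the first part. In the second part, the first claim is the product formula. The other claim follows from the first part with $\lambda=2\max(1,|t|)^{1/m}$ and $\Pi=[1/\lambda]t\Bx$.
\end{proof}

\subsection{The size of an adelic vector}

For $\beta\in\Ad^r$ put
\[
\sz\beta:=\prod_v\max(1,\|\beta_v\|_v).
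\]
The triangle inequality and the product formula give
\begin{equation}\label{size}
\sz{\beta+\beta'}\le2^m\sz\beta\sz{\beta'},\qquad \sz{tz}\ge|t|\quad\text{for }z\in K^r\smallsetminus\{0\}.
\end{equation}

\begin{lemma}\label{lem_size}
Let $s>r+1$ belong to a finite set that depends only on $n$. Then
\[
\int_{\Ad^r}\sz\beta^{-s}\dd\beta\lesssim1,\qquad\text{and}\qquad\sum_{z\in K^r}\sz{tz}^{-s}\lesssim1\quad\text{if }|t|\ge1 .
\]
\end{lemma}

\begin{proof}
The local integral at an infinite place is at most $C$. At a finite place it is at most $\sum_{j\ge0}q_v^{j(r-s)}$. So the integral is at most $C^m\zeta_K(s-r)\lesssim1$.

If $|t|\ge1$, the sets $tz+[1/3]\Bx^r$ are pairwise disjoint by lemma \ref{lem_box}. Each has volume at least $C^{-m}D^{-r/2}$, and on each we have $\sz\beta\le C^m\sz{tz}$. Hence the sum is $\lesssim$ the integral.
\end{proof}

\subsection{Fourier transforms of weights}

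Let $\psi=\prod_v\psi_v$ be Tate's standard character of $\Ad/K$ \cite{Tat67}. At a finite place, $\fd_v^{-1}$ is the largest fractional ideal on which $\psi_v$ is trivial. The measure $\mathrm dx$ is self-dual. Put $\widehat\Phi(\xi):=\int_{\Ad^n}\Phi(x)\psi(x\cdot\xi)\dd x$. For a Schwartz--Bruhat function $\Phi$, an idele $t$ and $y\in\Ad^n$, Poisson's formula reads
\begin{equation}\label{poisson}
\sum_{x\in K^n}\Phi(x/t)\psi(x\cdot y)=|t|^n\sum_{z\in K^n}\widehat\Phi\big(t(y-z)\big).
\end{equation}

\begin{lemma}\label{lem_fourier}
If $\Phi$ is a weight of complexity at most $S$, then $|\widehat\Phi(\xi)|\le C^m(SD)^{n+3}\sz\xi^{-n-3}$.
\end{lemma}

\begin{proof}
At a finite place, the local transform is bounded by $1$ and supported in $(\fm^{-1}\fd_v^{-1})^n$. It is therefore at most $\Nm(\fm\fd_v)^{n+3}\max(1,\|\xi_v\|_v)^{-n-3}$, where the norm is that of an ideal of $\OO_v$. At an infinite place, $2n+6$ integrations by parts give the bound $CS_v\max(1,\|\xi_v\|_v)^{-n-3}$. Now take the product over all places.
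\end{proof}

\subsection{A Tauberian lemma}

Our height zeta functions will grow like $|\im s|^{k}$ with $k$ proportional to $m$, and we must avoid losing a power of $k^k$. We use the classical smoothing argument from the Wiener--Ikehara theorem, but damp the Fej\'er kernel by a Gaussian of width $\sqrt k$.

\begin{lemma}\label{lem_tauber}
Let $N$ be a non-decreasing function on $\mathbb R$ that vanishes on $(-\infty,0)$. Suppose that $Z(s)=\int\exp(-sy)\dd N(y)$ converges for $\re s>a$. Suppose also that $(s-a)Z(s)$ extends holomorphically to a neighbourhood of the strip $a-\eta\le\re s\le a+1$, with value $\theta$ at $s=a$, and that in this strip
\[
|(s-a)Z(s)|\le E_0(2+|\im s|)^k
\]
for some $k\ge1$. Then for all $0<\varepsilon\le1$ and all real $y$,
\[
N(y)\exp(-ay)=\frac\theta a+O\Big(\varepsilon\theta+E_0(2/\varepsilon)^{Ck}\exp(-\eta y)\Big).
\]
\end{lemma}

\begin{proof}
Note that $\theta\ge0$. Put $F(y):=N(y)\exp(-ay)$ and $U:=C_0\varepsilon^{-2}$, where $C_0\ge1$ is an absolute constant. Define
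\[
\kappa(u):=c\,U\Big(\frac{\sin Uu}{Uu}\Big)^2\exp(-u^2/k),
\]
with $c$ chosen so that $\int\kappa=1$. Since $U,k\ge1$, the number $c$ lies between two positive absolute constants. Hence $\int_{|u|>\varepsilon}\kappa\ll1/(U\varepsilon)$. We fix $C_0$ so that this integral is at most $\varepsilon/2$.

We have $U(\sin(Uu)/(Uu))^2=\frac12\int_{-2U}^{2U}(1-\frac{|\xi|}{2U})\exp(i\xi u)\dd\xi$. So the entire function $\tilde\kappa(z):=\int\kappa(u)\exp(-zu)\dd u$ is an integral of Gaussians, and for $|\re z|\le1$,
\[
|\tilde\kappa(z)|\ll U\sqrt k\,\exp\Big(\frac k4-\frac k4\max(0,|\im z|-2U)^2\Big).
\]
By Laplace inversion,
\[
(F*\kappa)(y)=\frac1{2\pi i}\int_{\re s=a+1}\frac{Z(s)}s\,\tilde\kappa(s-a)\exp((s-a)y)\dd s .
\]
Move the line of integration to $\re s=a-\eta$. For $x\ge0$ we have $2+2U+x\le4U\exp(x)$, and $\int_{\mathbb R}\exp(kx-kx^2/4)\dd x\ll\exp(k)$. Therefore, with $E:=E_0(2/\varepsilon)^{Ck}$,
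\begin{equation}\label{smoothed}
(F*\kappa)(y)=\theta/a+O(E\exp(-\eta y))\qquad\text{for all real }y.
\end{equation}

Since $N$ is non-decreasing, $(F*\kappa)(y+\varepsilon)\ge(1-\varepsilon/2)\exp(-2a\varepsilon)F(y)$. With \eqref{smoothed}, this gives the upper bound in the lemma. In particular $F(y)\ll\theta+E\exp(-\eta y)$ for all $y$.

Monotonicity also gives
\[
(F*\kappa)(y-\varepsilon)\le\exp(2a\varepsilon)F(y)+\int_{|u|>\varepsilon}F(y-\varepsilon-u)\kappa(u)\dd u .
\]
We have $\int\kappa(u)\exp(\eta u)\dd u\ll\exp(k/4)$. So the upper bound for $F$ shows that the last integral is $O(\varepsilon\theta+E\exp(k/4-\eta y))$. The lower bound follows after enlarging $C$.
\end{proof}

\section{Circle method}\label{sec_circle}

In this section we prove theorem \ref{thm_naive}. The outline is Birch's \cite{Bir62}, and the use of adeles in the circle method goes back to Igusa \cite{Igu78} and Lachaud \cite{Lac82}. We fix $\Phi$, $t$ and $\nu$, with $T=|t|\ge1$. We also fix an idele $c$ with $|c_v|_v=\max(1,|\ff|_v)$ for all $v$. Then $|c|=H(\ff)^m\lesssim1$.

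\subsection{Initialisation and partition into major and minor arcs}

For $\alpha\in(\Ad/K)^R$ put
\[
G(\alpha):=\sum_{x\in K^n}\Phi(x/t)\,\psi(\alpha\cdot\ff(x)).
\]
The sum is finite, and by orthogonality
\begin{equation}\label{orth}
M(\Phi,t,\nu)=\int_{(\Ad/K)^R}G(\alpha)\psi(-\alpha\cdot\nu)\dd\alpha .
\end{equation}
We measure how well $\alpha$ can be approximated by the single number
\[
h(\alpha):=\inf_{z\in K^R}\sz{t^d(\alpha-z)} .
\]
In classical terms, its finite part is the norm of a denominator and its infinite part is the error of approximation. The number $\log h(\alpha)$ is the arithmetic counterpart of the degree of a linear functional in \cite{HL24}, which is the least degree of a divisor through which the functional factors.

For a parameter $Q\ge1$, let $\fM:=\{\beta\in\Ad^R:\sz\beta\le Q\}$. The \emph{major arcs} are the image of $t^{-d}\fM$ in $(\Ad/K)^R$, and the \emph{minor arcs} are their complement. By \eqref{size}, the map from $\fM$ to the major arcs is bijective as soon as
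\begin{equation}\label{disjoint}
2^mQ^2<T^d .
\end{equation}

\subsection{Weyl's inequality}

\subsubsection{The shrinking lemma}

Let $\Sigma$ be a symmetric $n\times n$ matrix with entries in $\Ad$. For ideles $u$ and $w$, put
\[
L(u,w):=\#\{(x,z)\in K^n\times K^n: x\in u\Bx^n,\ \Sigma x-z\in w\Bx^n\}.
\]
The two bounds below are uniform in $\Sigma$.

\begin{lemma}[Duality]\label{lem_dual}
We have $L(u,w)\lesssim|uw|^nL(w^{-1},u^{-1})$.
\end{lemma}

\begin{proof}
There is a Schwartz--Bruhat function $\varphi\ge0$ on $\Ad^n$ such that $\varphi\ge1$ on $\Bx^n$, $\widehat\varphi$ is supported in $\Bx^n$, and $\widehat\varphi\lesssim1$. Indeed, at a finite place take the indicator function of $(\fd_v^{-1})^n$. At an infinite place take a large multiple of $|g|^2$, where $\widehat g$ is a fixed non-negative bump function with small support around $0$.

Apply Poisson's formula in $z$, then in $x$, and use $y\cdot\Sigma x=x\cdot\Sigma y$:
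\begin{align*}
L(u,w)&\le\sum_{x,z\in K^n}\varphi(x/u)\,\varphi\big((\Sigma x-z)/w\big)\\
&=|w|^n\sum_{y\in K^n}\widehat\varphi(-wy)\sum_{x\in K^n}\varphi(x/u)\psi(x\cdot\Sigma y)\\
&=|uw|^n\sum_{y,z'\in K^n}\widehat\varphi(-wy)\,\widehat\varphi\big(u(\Sigma y-z')\big).
\end{align*}
The last sum has at most $L(w^{-1},u^{-1})$ non-zero terms, and each is $\lesssim1$.
\end{proof}

The next lemma replaces Davenport's \cite[lemma 12.6]{Dav05}. We deduce it from duality and an approximate convexity of the logarithm of the counting function.

\begin{lemma}[Shrinking lemma]\label{lem_shrink}
Let $j,k\ge1$ be integers, and let $u,w$ be ideles with $uw=[1/j]$. Then
\[
L(u,w)\lesssim k^{mn}\,L([1/k]u,[1/k]w).
\]
\end{lemma}

\begin{proof}
Let $\Lambda:=\{(x,\Sigma x-z):x,z\in K^n\}$ and $\Pi:=u\Bx^n\times w\Bx^n$. Put
\[
\ell(\lambda):=\#(\Lambda\cap[\lambda]\Pi)=L([\lambda]u,[\lambda]w).
\]
Since $w^{-1}=[j]u$ and $u^{-1}=[j]w$, lemma \ref{lem_dual} says that
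\begin{equation}\label{dual}
\ell(\lambda)\lesssim(\lambda^2/j)^{mn}\,\ell(j/\lambda)\qquad\text{for all }\lambda>0 .
\end{equation}
We claim that
\begin{equation}\label{convex}
\ell(1)\,\ell(j)\lesssim\ell(1/k)\,\ell(jk).
\end{equation}

Let $E$ be a maximal subset of $\Lambda\cap\Pi$ in which no two distinct points differ by an element of $[2/k]\Pi$. By maximality and lemma \ref{lem_box},
\[
\ell(1)\le\#E\cdot\ell(2/k)\lesssim\#E\cdot\ell(1/k).
\]
Consider the sums $jk\xi+\xi'$ with $\xi\in E$ and $\xi'\in\Lambda\cap[j]\Pi$. As $jk$ is an integer, they lie in $\Lambda\cap[2jk]\Pi$.

These sums are pairwise distinct. Indeed, an equality between two of them gives $jk(\xi_1-\xi_2)\in[2j]\Pi$. So $\xi_1-\xi_2$ satisfies the conditions defining $[2/k]\Pi$ at the infinite places. It also satisfies them at the finite places, because $\xi_1,\xi_2\in\Pi$. Hence $\xi_1=\xi_2$.

It follows that $\#E\cdot\ell(j)\le\ell(2jk)\lesssim\ell(jk)$, which proves \eqref{convex}.

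Now apply \eqref{dual} with $\lambda=1$, then \eqref{convex}, then \eqref{dual} with $\lambda=jk$:
\[
\ell(1)^2\lesssim j^{-mn}\ell(1)\ell(j)\lesssim j^{-mn}\ell(1/k)\ell(jk)\lesssim k^{2mn}\ell(1/k)^2 .\qedhere
\]
\end{proof}

\subsubsection{Weyl differencing}

Let $\Gamma_i$ be the symmetric $d$-linear form with $\Gamma_i(x,\dots,x)=d!\,f_i(x)$. For a tuple of vectors $\hh=(h_1,\dots,h_{d-1})$, let $\Psi(\hh)$ be the $n\times R$ matrix defined by
\[
x\cdot\Psi(\hh)\alpha=\sum_{i=1}^R\alpha_i\Gamma_i(h_1,\dots,h_{d-1},x).
\]
If $\alpha$ and all the vectors except $h_i$ are fixed, then $\Psi(\hh)\alpha=\Sigma h_i$ for a symmetric matrix $\Sigma$.

\begin{lemma}\label{lem_weyl}
Let $k\ge1$ be an integer such that $P:=T/k^m\ge1$. For every $\alpha$, at least one of the following holds:
\[
G(\alpha)\lesssim T^nP^{-(n-n^*)/2^{d-1}},\qquad\text{or}\qquad h(\alpha)\lesssim P^{R(d-1)} .
\]
\end{lemma}

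\begin{proof}
\emph{Differencing.} Let $\mathcal H:=K^n\cap[2]t\Bx^n$. By lemma \ref{lem_box}, $\#\mathcal H\lesssim T^n$. Differencing $d-1$ times with the Cauchy--Schwarz inequality gives
\[
|G(\alpha)|^{2^{d-1}}\le(\#\mathcal H)^{2^{d-1}-d}\sum_{\hh\in\mathcal H^{d-1}}\Big|\sum_{x\in K^n}\Phi_\hh(x/t)\,\psi(x\cdot\Psi(\hh)\alpha)\Big|.
\]
Here $\Phi_\hh$ is a product of $2^{d-1}$ translates of $\Phi$ or $\overline\Phi$. The translation vectors are integral at the finite places, and one of them is zero. So $\Phi_\hh$ is a weight of complexity $\lesssim1$. By \eqref{poisson} and lemma \ref{lem_fourier},
\begin{equation}\label{differenced}
\big(T^{-n}|G(\alpha)|\big)^{2^{d-1}}\lesssim T^{-(d-1)n}\sum_{\hh\in\mathcal H^{d-1}}\ \sum_{z\in K^n}\sz{t(\Psi(\hh)\alpha-z)}^{-n-3}.
\end{equation}

For $0\le i\le d-1$, let $N_i$ be the number of pairs $(\hh,z)\in(K^n)^{d-1}\times K^n$ such that
\[
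h_1,\dots,h_i\in[1/k]t\Bx^n,\qquad h_{i+1},\dots,h_{d-1}\in t\Bx^n,\qquad\Psi(\hh)\alpha-z\in[k^{-i}]t^{-1}\Bx^n .
\]
By \eqref{size} we have $\sz\xi^{-n-3}\lesssim\int_{\xi+\Bx^n}\sz y^{-n-3}\dd y$. So, by lemma \ref{lem_size}, the double sum in \eqref{differenced} is
\[
\lesssim\sup_{y\in\Ad^n}\#\{(\hh,z)\in\mathcal H^{d-1}\times K^n:t(\Psi(\hh)\alpha-z)\in y+\Bx^n\}.
\]
When all the vectors except $h_i$ are fixed, the pairs $(h_i,\Psi(\hh)\alpha-z)$ with $h_i,z\in K^n$ form a group. Applying the first part of lemma \ref{lem_box} once for each $i$, we find that the supremum is $\lesssim N_0$.

\emph{Shrinking.} Apply lemma \ref{lem_shrink} in the variable $h_{i+1}$, with $u=t$ and $j=k^i$. It gives $N_i\lesssim k^{mn}N_{i+1}$. Therefore
\begin{equation}\label{shrunk}
\big(T^{-n}|G(\alpha)|\big)^{2^{d-1}}\lesssim P^{-(d-1)n}N_{d-1}.
\end{equation}
Put $p:=[1/k]t$, an idele of norm $P$. The pairs counted by $N_{d-1}$ are those with $h_i\in p\Bx^n$ for all $i$ and $\Psi(\hh)\alpha-z\in p^{d-1}t^{-d}\Bx^n$.

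\emph{First case: $\rk\Psi(\hh)<R$ for all these pairs.} The variety $\mathcal V:=\{\hh:\rk\Psi(\hh)<R\}$ is a cone, so each of its components meets the diagonal. Its intersection with the diagonal has dimension $n^*$. Hence $\dim\mathcal V\le(d-2)n+n^*$. By B\'ezout's theorem, the degrees of its components add up to at most $C$.

It follows that for every finite set $I\subset K$, at most $C(\#I)^{\dim\mathcal V}$ points of $\mathcal V$ have all their coordinates in $I$. To see this, slice each component along a coordinate that is not constant on it, and use induction on the dimension.

Take $I=K\cap p\Bx$, so that $\#I\lesssim P$. For each $\hh$ there are $\lesssim1$ values of $z$, since $|p^{d-1}t^{-d}|\le1$. Thus $N_{d-1}\lesssim P^{(d-2)n+n^*}$, and \eqref{shrunk} gives the first alternative.

\emph{Second case: $\rk\Psi(\hh)=R$ for one of these pairs.} Choose $R$ rows of $\Psi(\hh)$ forming a matrix $\Psi_0$ with determinant $q\in K^\times$. Let $z_0$ consist of the corresponding entries of $z$. The entries of $\Psi_0$ and of $t^d(\Psi_0\alpha-z_0)$ all lie in $b\Bx$, where $b:=[C]cp^{d-1}$. Put $b':=[R!]b^R$. Then $q\in b'\Bx$, and Cramer's rule gives
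\[
t^d(\alpha-\Psi_0^{-1}z_0)\in q^{-1}b'\Bx^R .
\]
Since $q\in b'\Bx$, every component of the idele $q^{-1}b'$ has absolute value at least $1$. Hence, by the product formula,
\[
h(\alpha)\le C^m|q^{-1}b'|=C^m|b'|\lesssim P^{R(d-1)}.\qedhere
\]
\end{proof}

Set
\[
\gamma:=\frac{n-n^*}{R(d-1)2^{d-1}} .
\]
Condition \eqref{birch} says exactly that $\gamma>R+1$.

\begin{proposition}[Weyl's inequality]\label{prop_weyl}
For all $\alpha$ we have
\[
G(\alpha)\lesssim T^n\min\big(h(\alpha),T^{R(d-1)}\big)^{-\gamma}.
\]
\end{proposition}

\begin{proof}
Write the second alternative of lemma \ref{lem_weyl} as $h(\alpha)\le\Delta^{A_0}P^{R(d-1)}$. Define $P_0\le T$ by
\[
2\Delta^{A_0}P_0^{R(d-1)}=\min\big(h(\alpha),T^{R(d-1)}\big).
\]
If $P_0<2^m$, the minimum is $\lesssim1$, and the trivial bound $G(\alpha)\lesssim T^n$ suffices. Otherwise take $k=\lceil(T/P_0)^{1/m}\rceil$, so that $1\le2^{-m}P_0\le P\le P_0$. The second alternative is then impossible, and the first one is the required bound.
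\end{proof}

\subsection{Major arcs}

For $\beta\in\Ad^R$ put
\[
I(\beta):=\int_{\Ad^n}\Phi(x)\psi(\beta\cdot\ff(x))\dd x .
\]
This integral contains both the complete exponential sum and the oscillatory integral of the classical method.

\begin{lemma}\label{lem_major}
With $A_1:=(2n+6)(n+3)$, we have
\[
G(t^{-d}\beta)-T^nI(\beta)\lesssim T^{n-1}\sz\beta^{A_1}\qquad\text{and}\qquad I(\beta)\lesssim\sz\beta^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Let $F(x):=\Phi(x)\psi(\beta\cdot\ff(x))$, and put $Q_v:=|c_v|_v\max(1,\|\beta_v\|_v)$. At a finite place, the function $\psi_v(\beta_v\cdot\ff(x))$ on $\OO_v^n$ is periodic modulo the ideal of norm $Q_v$. It equals $1$ if $Q_v=1$. At an infinite place, its derivatives of order at most $2n+6$ are bounded by $CQ_v^{2n+6}$ on the support of $\Phi_v$. So $F$ is a weight of complexity $\lesssim\sz\beta^{2n+6}$.

By homogeneity, $G(t^{-d}\beta)=\sum_xF(x/t)$. In Poisson's formula \eqref{poisson}, the term $z=0$ is $T^nI(\beta)$. By lemma \ref{lem_fourier}, the other terms contribute
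\[
\lesssim T^n\sz\beta^{A_1}\sum_{z\ne0}\sz{tz}^{-n-3}\le T^{n-1}\sz\beta^{A_1}\sum_{z}\sz{tz}^{-n-2}\lesssim T^{n-1}\sz\beta^{A_1}.
\]
Here we used \eqref{size} and lemma \ref{lem_size}. This proves the first bound.

For the second bound, note that $I(\beta)$ does not depend on $t$. Fix $\beta$, take $t=[\lambda]$, and let $\lambda\to\infty$. For $z\neq0$, \eqref{size} gives $T^d\le2^m\sz\beta\sz{\beta-t^dz}$. So $h(t^{-d}\beta)=\sz\beta$ once $\lambda$ is large. Divide the inequality of proposition \ref{prop_weyl} by $T^n$, and pass to the limit using the first bound.
\end{proof}

\begin{lemma}[Local densities]\label{lem_density}
The densities $\sigma_v$ exist and are continuous, the product $\fS$ converges absolutely, and
\[
\fS=\int_{\Ad^R}I(\beta)\psi(-\beta\cdot t^{-d}\nu)\dd\beta\lesssim1 .
\]
\end{lemma}

\begin{proof}
By lemmas \ref{lem_major} and \ref{lem_size}, $\int|I|\lesssim1$. We have $I=D^{-n/2}\prod_vI_v$, where
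\[
I_v(\beta_v):=\int_{K_v^n}\Phi_v(x)\psi_v(\beta_v\cdot\ff(x))\dd x_v .
\]
For almost all $v$, the function $I_v$ equals $1$ on $\OO_v^R$. The finiteness of $\int|I|$ holds for every weight. So we may replace finitely many components of $\Phi$ by non-zero, non-negative ones. We deduce that each $I_v$ is integrable and that $\prod_v\int|I_v|$ converges.

Now $I_v$ is the Fourier transform of the push-forward of $\Phi_v\,\mathrm dx_v$ by $\ff$. By Fourier inversion, that measure has the continuous density
\[
\sigma_v(y)=(\Nm\fd_v)^{-R}\int_{K_v^R}I_v(\beta_v)\psi_v(-\beta_v\cdot y)\dd\beta_v ,
\]
where $\Nm\fd_v:=1$ at the infinite places. For almost all $v$ this gives $|\sigma_v(t_v^{-d}\nu)-1|\le\int|I_v|-1$. So the product converges absolutely. Finally, the integral in the statement equals $D^{-n/2}D^{-R/2}D^R\prod_v\sigma_v(t_v^{-d}\nu)=\fS$.
\end{proof}

\subsection{Minor arcs}

Put $\varepsilon_0:=(\gamma-R-1)/2>0$. Lemma \ref{lem_size}, with $s=\gamma-\varepsilon_0$, gives
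\begin{equation}\label{tail}
\int_{\sz\beta>Q}\sz\beta^{-\gamma}\dd\beta\lesssim Q^{-\varepsilon_0}.
\end{equation}
Put also $\varepsilon_1:=\gamma R(d-1)-Rd$. It is positive, because $\gamma>2$ and $2(d-1)\ge d$.

\begin{proposition}\label{prop_minor}
The integral of $|G|$ over the minor arcs is $\lesssim T^a(Q^{-\varepsilon_0}+T^{-\varepsilon_1})$.
\end{proposition}

\begin{proof}
Proposition \ref{prop_weyl} gives
\[
T^{-n}G(\alpha)\lesssim T^{-\gamma R(d-1)}+\sum_{z\in K^R}\sz{t^d(\alpha-z)}^{-\gamma}.
\]
The first term contributes at most $T^{-Rd-\varepsilon_1}$, since $(\Ad/K)^R$ has volume $1$. On the minor arcs we have $\sz{t^d(\alpha-z)}>Q$ for every $z$. Unfolding the sum and putting $\beta=t^d(\alpha-z)$, we see that the second term contributes at most $T^{-Rd}$ times the integral in \eqref{tail}.
\end{proof}

\subsection{Conclusion for the naive count}

\begin{proof}[Proof of theorem \ref{thm_naive}]
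The claims about $\fS$ are lemma \ref{lem_density}. If $T\le2^m$, both $M(\Phi,t,\nu)$ and $\fS T^a$ are $\lesssim1$, and there is nothing more to prove.

Suppose $T>2^m$, and define $Q$ by $Q^{A_1+R+2}=T^{1/2}$. Then \eqref{disjoint} holds. By lemma \ref{lem_size}, the volume of $\fM$ is $\lesssim Q^{R+2}$. So by lemma \ref{lem_major}, the contribution of the major arcs to \eqref{orth} is
\[
T^a\int_\fM I(\beta)\psi(-\beta\cdot t^{-d}\nu)\dd\beta ,
\]
up to an error $\lesssim T^{a-1}Q^{A_1+R+2}=T^{a-1/2}$. By lemma \ref{lem_major} and \eqref{tail}, extending the integral to $\Ad^R$ costs $\lesssim T^aQ^{-\varepsilon_0}$. The extended integral is $\fS$, by lemma \ref{lem_density}. Proposition \ref{prop_minor} bounds the minor arcs. Every error is $\lesssim T^{a-\eta}$.
\end{proof}

\section{The set of rational points}\label{sec_points}

From now on $X$ is smooth and $\nu=0$. We redefine
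\[
\Delta:=\delta^m=2^mD\,H(\ff)^m\,\Nm\fm .
\]
We need two known bounds for $\rho_K$. Louboutin \cite{Lou00} proved that $\rho_K\le\big(\frac{\exp(1)\log D}{2(m-1)}\big)^{m-1}$ for $m\ge2$, and the right-hand side is at most $D^{1/2}$. Zimmert \cite{Zim81} proved that the regulator divided by the number of roots of unity is bounded below by an absolute positive constant. With the class number formula, these give
\begin{equation}\label{residue}
D^{-1/2}\ll\rho_K\le D^{1/2}.
\end{equation}

On the ideles we use $\mathrm d^\times t=\prod_v\mathrm d^\times t_v$. Here $\mathrm d^\times t_v$ is $\mathrm dt_v/|t_v|_v$ at an infinite place, and $(1-q_v^{-1})^{-1}\mathrm dt_v/|t_v|_v$ at a finite place. By \cite{Tat67}, for a function $g$ on $\mathbb R_{>0}$,
\begin{equation}\label{tate}
\int_{\Ad^\times/K^\times}g(|t|)\dd^\times t=\rho_KD^{1/2}\int_0^\infty g(T)\frac{\mathrm dT}T .
\end{equation}

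\subsection{Inclusion-exclusion and the height zeta function}

Put
\[
Z(s):=\sum_{x\in X(K)\cap\Omega}H(x)^{-ms}.
\]

\begin{proposition}\label{prop_zeta}
The series $Z(s)$ converges for $\re s>a$. The function $(s-a)Z(s)$ extends holomorphically to a neighbourhood of the strip $a-\eta\le\re s\le a+1$, and its value at $s=a$ is $\tau(\Omega)$. In this strip,
\[
|(s-a)Z(s)|\le\Delta^A(2+|\im s|)^{Am}.
\]
\end{proposition}

\begin{proof}
\emph{Choice of weights.} At each infinite place, fix a smooth function $\varphi_v\ge0$ supported in $[1/2,1]$, with $\int_{K_v^\times}\varphi_v(|u|_v)\dd^\times u=1$. We use the same function at all real places, and the same function at all complex places. For $a-1\le\re s\le a+2$, define a weight $\Phi_s$ as follows.
\begin{itemize}
\item At an infinite place, its component is $\varphi_v(\|y\|_v)\|y\|_v^{-s}$.
\item At $v\mid\fm$, it is the indicator function of the vectors $y$ with $\|y\|_v=1$ that reduce into $W_v$.
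\item Elsewhere, it is the indicator function of $\OO_v^n$.
\end{itemize}
Its complexity is at most $\Nm\fm\,(2+|\im s|)^{Am}$. Put $\Delta_s:=\Delta(2+|\im s|)^m$.

Let $\Phi_s^*$ be obtained from $\Phi_s$ by replacing each component of the third kind by the indicator function of $\{\|y\|_v=1\}$. Put
\[
M_s^*(t):=\sum_{x\in Y(K)}\Phi_s^*(x/t).
\]
This is a function on $\Ad^\times/K^\times$. Both $M_s^*(t)$ and $M(\Phi_s,t,0)$ vanish for $|t|<1$, by lemma \ref{lem_box} and because $\Phi_s(0)=0$.

\emph{Inclusion-exclusion.} For an ideal $\fb$ prime to $\fm$, let $t_\fb$ be an idele that generates $\fb$ and equals $1$ at all places not dividing $\fb$. It has norm $1/\Nm\fb$. For $T=|t|\ge1$, M\"obius inversion gives
\[
M_s^*(t)=\sum_{\substack{\fb+\fm=\OO_K\\ \Nm\fb\le T}}\mu(\fb)\,M(\Phi_s,tt_\fb,0).
\]
Apply theorem \ref{thm_naive} to each term. Since $\nu=0$, the constant $\fS=\fS(s)$ does not depend on the idele. Since $a\ge3$, we have
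\[
\sum_\fb(\Nm\fb)^{\eta-a}\le\zeta_K(2)\le2^m\qquad\text{and}\qquad\sum_{\Nm\fb>T}(\Nm\fb)^{-a}\le\frac{2^m}T .
\]
Therefore
\begin{equation}\label{primitive}
M_s^*(t)=\fS^*(s)T^a+E_s(t),\qquad|E_s(t)|\le\Delta_s^AT^{a-\eta},\qquad|\fS^*(s)|\le\Delta_s^A,
\end{equation}
where $\fS^*(s):=\fS(s)\prod_v(1-q_v^{-a})$, the product being over the finite places $v\nmid\fm$.

\emph{The constant.} Let $v\nmid\fm$ be finite. By homogeneity, the density at $0$ attached to $\{\|y\|_v<1\}$ is $q_v^{-a}$ times the density attached to $\OO_v^n$. So $(1-q_v^{-a})\sigma_v(0)$ is the density at $0$ attached to $\Phi^*_{s,v}$.

At every place, $\Phi^*_{s,v}$ has compact support avoiding the origin, and $\ff$ is a submersion along $Y$. Hence the density at $0$ is the integral of $\Phi^*_{s,v}$ against the Leray measure. Thus
\[
\fS^*(s)=D^{-(n-R)/2}\prod_v\int_{Y(K_v)}\Phi^*_{s,v}\dd\lambda_v .
\]
In particular $\fS^*(s)$ and $E_s(t)$ are holomorphic in $s$. At $s=a$ we use \eqref{leray}. The factor at an infinite place is $\tau_v(\Omega_v)$, and the factor at a finite place is $(1-q_v^{-1})\tau_v(\Omega_v)$. As $n-R=e+1$, we obtain
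\begin{equation}\label{constant}
\rho_KD^{1/2}\fS^*(a)=\tau(\Omega).
\end{equation}

\emph{Unfolding.} For $x\in Y(K)$ we have $\prod_v\|x/t_v\|_v=H(x)^m/|t|$. So the integral $\int_{\Ad^\times}\Phi_s^*(x/t)|t|^{-s}\dd^\times t$ equals $H(x)^{-ms}$ if $[x]\in\Omega$, and $0$ otherwise. Sum this over $X(K)=Y(K)/K^\times$, and use \eqref{primitive} and \eqref{tate}:
\[
Z(s)=\int_{\Ad^\times/K^\times}M_s^*(t)|t|^{-s}\dd^\times t=\frac{\rho_KD^{1/2}\fS^*(s)}{s-a}+\int_{|t|\ge1}E_s(t)|t|^{-s}\dd^\times t .
\]
The last integral is also taken over idele classes. For real $s\in(a,a+2]$ everything being unfolded is non-negative, so this computation proves convergence. The identity then holds for all $s$ with $a<\re s\le a+2$.

By \eqref{primitive}, \eqref{tate} and \eqref{residue}, the last integral is holomorphic for $a-\eta<\re s<a+2$. It is bounded by $\Delta_s^A$ when $a-\eta/2\le\re s\le a+1$. Replacing $\eta$ by $\eta/2$ and using \eqref{constant} completes the proof.
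\end{proof}

\subsection{Bounding Peyre's constant}

To obtain a relative error, we need a lower bound for the main term.

\begin{proposition}\label{prop_euler}
Put $\Delta_0:=2^mH(\ff)^m\Nm\fm$. If $\Omega\ne\varnothing$, then
\[
\Delta_0^{-A}\le\frac{\tau(\Omega)}{\rho_KD^{-e/2}}\le\Delta_0^A .
\]
In particular $\Delta^{-A}\le\tau(\Omega)\le\Delta^A$.
\end{proposition}

\begin{proof}
\emph{A certificate of smoothness.} Let $F_1,F_2,\dots$ be the list consisting of the $f_i$ and the maximal minors of the Jacobian matrix. These forms have no common non-zero geometric zero. By Macaulay's theorem, their ideal contains every form of degree $N_0:=n\max_j\deg F_j$. So there are identities
\begin{equation}\label{nullst}
x_i^{N_0}=\sum_jg_{ij}F_j\qquad(1\le i\le n),
\end{equation}
where the $g_{ij}$ are forms over $K$.

The coefficients of the $g_{ij}$ solve a linear system of bounded size. By Cramer's rule, we may take them to be fractions with a common denominator $q\in K^\times$, such that the numerators and $q$ are integer polynomials of bounded degree and size in the coefficients of $\ff$. These polynomials are at most $C_v\max(1,|\ff|_v)^A$ in absolute value at $v$, where $C_v=1$ at the finite places and $C_v=C$ at the others. So the coefficients of the $g_{ij}$ are bounded at $v$ by the number
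\[
C_v\max(1,|\ff|_v)^A/|q|_v\ \ge1 .
\]
By the product formula, the product of these numbers over all $v$ is at most $\Delta_0^A$.

Let $q_0$ be a large integer depending only on $n$. The product of the $q_v$ that are at most $q_0$ is bounded by $(q_0!)^m$. We can therefore choose numbers $b_v$, each equal to $1$ or at least $2$, with $\prod_vb_v\le\Delta_0^A$ and the following properties.
\begin{itemize}
\item The coefficients of $\ff$ and of the $g_{ij}$ are at most $b_v$ in absolute value at $v$.
\item At a finite place, $\#(\OO_v/\fm\OO_v)\le b_v$.
\item We have $b_v\ge2$ if $v$ is infinite or if $q_v\le q_0$.
\end{itemize}

\emph{Places with $b_v=1$.} Here $\Omega_v=X(K_v)$. The identities \eqref{nullst} reduce modulo $v$, so $X$ reduces to a smooth complete intersection $\overline X$ of dimension $e$. By Hensel's lemma, $\tau_v(\Omega_v)=q_v^{-e}\#\overline X(\mathbb F_{q_v})$. Deligne's theorem \cite[th\'eor\`eme 8.1]{Del74} gives $\#\overline X(\mathbb F_{q_v})=\#\PP^e(\mathbb F_{q_v})+O(q_v^{e/2})$. Since $e\ge3$, it follows that
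\[
(1-q_v^{-1})\tau_v(\Omega_v)=1+O(q_v^{-3/2}).
\]
We have $\sum_vq_v^{-3/2}\le m\zeta(3/2)$. So if $q_0$ is large enough, the product of these factors lies between $C^{-m}$ and $C^m$.

\emph{Places with $b_v\ge2$.} It remains to show that $b_v^{-A}\le\tau_v(\Omega_v)\le b_v^A$. Let $Y_v$ be the set of $y\in Y(K_v)$ that lie above $\Omega_v$ and satisfy $1/2\le\|y\|_v\le2$. By \eqref{leray}, the numbers $\tau_v(\Omega_v)$ and $\lambda_v(Y_v)$ agree up to a factor between $C^{-1}$ and $C$.

Let $J$ be a maximal minor of the Jacobian matrix. Where $J\neq0$, the measure $\lambda_v$ is $|J|_v^{-1}$ times the Haar measure in the $n-R$ complementary coordinates. On $Y_v$ every such minor satisfies $|J|_v\le b_v^A$. By \eqref{nullst}, at each point of $Y_v$ some minor satisfies $|J|_v\ge b_v^{-A}$.

On the part of $Y_v$ where a given minor satisfies this lower bound, the projection to the complementary coordinates is at most $d^R$-to-one, by B\'ezout's theorem. Its image has measure at most $C$. Summing over the minors gives $\lambda_v(Y_v)\le b_v^A$.

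For the lower bound, choose $y\in Y_v$ with $\|y\|_v=1$, and a minor with $|J(y)|_v\ge b_v^{-A}$. The inverse of the corresponding block of the Jacobian matrix has entries at most $b_v^A$. The Taylor coefficients of $\ff$ at $y$ satisfy the same bound. We apply the contraction mapping form of the implicit function theorem, which is Hensel's lemma if $v$ is finite. Given $A_2$, it provides $A_3$, depending only on $A_2$ and $n$, with the following property: every change of the $n-R$ complementary coordinates of $y$ by at most $b_v^{-A_3}$ extends to a point $y'\in Y(K_v)$ with $\|y'-y\|_v\le b_v^{-A_2}$.

If $A_2$ is large enough in terms of $n$, then $J(y')\neq0$ and $1/2\le\|y'\|_v\le2$. At a finite place we also have $y'\equiv y$ modulo $\fm\OO_v$. So $y'\in Y_v$. It follows that $\lambda_v(Y_v)\ge b_v^{-A}$.

Multiplying over all places gives the first claim. The second follows from \eqref{residue}.
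\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of theorem \ref{thm_main}]
The bounds on $\tau(\Omega)$ are in proposition \ref{prop_euler}. Apply lemma \ref{lem_tauber} to $N(y):=N_K(\exp(y/m)\mid\Omega)$. By proposition \ref{prop_zeta}, we may take $\theta=\tau(\Omega)$, $E_0=\delta^{Am}$ and $k=Am$. Put $y=m\log B$, and divide by $\tau(\Omega)/a$, using $\tau(\Omega)\ge\delta^{-Am}$ and $\delta\ge2$.

We obtain constants $A_4\ge1$ and $\eta_4>0$, depending only on $n$, such that
\[
\frac{a\,N_K(B\mid\Omega)}{\tau(\Omega)B^{ma}}=1+O\Big(\varepsilon+\big(\delta^{A_4}\varepsilon^{-A_4}B^{-\eta_4}\big)^m\Big)
\]
for all $0<\varepsilon\le1$. Suppose $B\ge\delta^{3A_4/\eta_4}$, and take $\varepsilon=B^{-\eta_4/(3A_4)}$. The quantity raised to the power $m$ is then at most $B^{-\eta_4/3}\le\varepsilon\le1$. So the whole error is $O(\varepsilon)$, as required.
\end{proof}

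\begin{proof}[Proof of corollary \ref{cor_search}]
Take $B=\delta^A$ with $A$ large. Since $\delta\ge2$, the relative error in theorem \ref{thm_main} is at most $1/2$. Hence $N_K(B\mid\Omega)>0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_tower}]
The variety $X$ has points over every completion of $K$, and $H(\ff)$ does not depend on $K$. Take $\fm=\OO_K$, so that $\delta=2\,\rd_KH(\ff)$. For $B\ge\delta^A$ with $A$ large, the relative error in theorem \ref{thm_main} is at most $1/2$. The formula for $\log N_K(B)$ then follows from proposition \ref{prop_euler}.

Now let $F$ be a field with $K_0\subset F\subsetneq K$. Then $[F:\Q]\le m/2$ and $\rd_F\le\rd_K$. Applying theorem \ref{thm_main} over $F$ and over $K$, we find a constant $A_5$, depending only on $n$, such that
\[
N_F(B)\le\delta^{A_5m}B^{am/2}\qquad\text{and}\qquad N_K(B)\ge\delta^{-A_5m}B^{am}.
\]
There are at most $2^m$ such fields $F$. Indeed, fix an embedding of $K$ into $\mathbb C$; then $F$ is determined by the set of embeddings that agree with it on $F$. So the proportion of points that do not generate $K$ over $K_0$ is at most $(2\delta^{2A_5}B^{-a/2})^m$. This is at most $1/2$ once $A$ is large enough.
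\end{proof}

{\small
\begin{thebibliography}{FMT89}

\bibitem[Bir62]{Bir62} B.~J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. London Ser. A} 265 (1962), 245--263.

\bibitem[Dav05]{Dav05} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\bibitem[Del74]{Del74} P. Deligne, La conjecture de Weil I, \emph{Publ. Math. IH\'ES} 43 (1974), 273--307.

\bibitem[FMT89]{FMT89} J. Franke, Yu.~I. Manin and Yu. Tschinkel, Rational points of bounded height on Fano varieties, \emph{Invent. Math.} 95 (1989), 421--435.

\bibitem[FM17]{FM17} C. Frei and M. Madritsch, Forms of differing degrees over number fields, \emph{Mathematika} 63 (2017), 92--123.

\bibitem[GS64]{GS64} E.~S. Golod and I.~R. Shafarevich, On the class field tower, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964), 261--272.

\bibitem[HL24]{HL24} M. Hase-Liu, A higher genus circle method and an application to geometric Manin's conjecture, preprint, 2024.

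\bibitem[Igu78]{Igu78} J.-I. Igusa, \emph{Lectures on forms of higher degree}, Tata Institute of Fundamental Research, 1978.

\bibitem[vI20]{vI20} J.-W.~M. van Ittersum, Quantitative results on Diophantine equations in many variables, \emph{Acta Arith.} 194 (2020), 219--240.

\bibitem[Lac82]{Lac82} G. Lachaud, Une pr\'esentation ad\'elique de la s\'erie singuli\`ere et du probl\`eme de Waring, \emph{Enseign. Math.} 28 (1982), 139--169.

\bibitem[LM04]{LM04} T. Loher and D. Masser, Uniformly counting points of bounded height, \emph{Acta Arith.} 113 (2004), 277--297.

\bibitem[Lou00]{Lou00} S. Louboutin, Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers, \emph{J. Number Theory} 85 (2000), 263--282.

\bibitem[Lou15]{Lou15} D. Loughran, Rational points of bounded height and the Weil restriction, \emph{Israel J. Math.} 210 (2015), 47--79.

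\bibitem[Pey95]{Pey95} E. Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \emph{Duke Math. J.} 79 (1995), 101--218.

\bibitem[Ski97]{Ski97} C.~M. Skinner, Forms over number fields and weak approximation, \emph{Compositio Math.} 106 (1997), 11--29.

\bibitem[Tat67]{Tat67} J. Tate, Fourier analysis in number fields and Hecke's zeta-functions, in \emph{Algebraic number theory} (J.~W.~S. Cassels and A. Fr\"ohlich, eds.), Academic Press, 1967, 305--347.

\bibitem[Vaa87]{Vaa87} J.~D. Vaaler, Small zeros of quadratic forms over number fields, \emph{Trans. Amer. Math. Soc.} 302 (1987), 281--296.

\bibitem[Wid10]{Wid10} M. Widmer, Counting primitive points of bounded height, \emph{Trans. Amer. Math. Soc.} 362 (2010), 4793--4829.

\bibitem[Zim81]{Zim81} R. Zimmert, Ideale kleiner Norm in Idealklassen und eine Regulatorabsch\"atzung, \emph{Invent. Math.} 62 (1981), 367--380.

\end{thebibliography}
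}

\end{document}
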